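\documentclass[11pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{{\rm d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Ss}{\mathsf{S}}
\newcommand{\Ms}{\mathsf{M}}
\newcommand{\Rs}{\mathsf{R}}
\newcommand{\cs}{\mathsf{c}}
\newcommand{\ms}{\mathsf{m}}
\newcommand{\ns}{\mathsf{n}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Real}{Re}

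\begin{document}

\title{The maximal spin of a massive Green-hyperbolic field on vacuum spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Free quantum fields on curved spacetimes are described by Green-hyperbolic operators. We determine which massive particles such operators can describe on vacuum backgrounds. Consider any covariant, formally hermitian linear field equation with finitely many components, of any order and with any curvature couplings. If it has Green operators and quantum states (Hadamard states, for bosons) locally on every Ricci-flat spacetime, then its massive particles have spin at most $2$. If the same holds on every spacetime obeying the dominant energy condition, the bound is $3/2$. Both bounds are attained. The main step shows that causality and positivity fix the scattering of every polarisation by a weak gravitational wave through second order. For spin above $2$, the resulting amplitude has a pole that no differential operator can produce.
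\end{abstract}

\section{Introduction}

The free quantum fields used on curved spacetimes are built from Green-hyperbolic operators, that is, differential operators with advanced and retarded Green operators~\cite{Baer,BaerGinoux}. This class admits equations with constraints, such as the Proca equation for massive spin $1$. Fewster~\cite{FewsterPol} computed the polarisation set of the Proca propagator and found that it records the constraint while hiding the physical polarisations. In~\cite{FewsterHad} he extended the Hadamard condition to a general class of Green-hyperbolic operators. It is natural to ask how far this framework reaches. Which massive particles can be described by a Green-hyperbolic operator whose quantum field has physical states?

In other language, the question goes back to Fierz and Pauli~\cite{FP}. Buchdahl~\cite{Buchdahl} found that minimally coupled higher spin equations are incompatible unless the curvature is restricted. Velo and Zwanziger~\cite{VZ} found that a compatible equation may still propagate faster than light. Good equations are known for spins $3/2$ and $2$ on Einstein spacetimes~\cite{DeserWaldron,BGKP}, and it is widely believed that there are none beyond spin $2$. The obstacle to a proof is that one particle has infinitely many descriptions, which differ in their auxiliary components, their order and their curvature couplings. This paper treats all of them together.

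A \emph{linear theory} consists of two pieces of data. The first is a finite-dimensional representation $\varrho$ of $SL(2,\CC)$ on a complex vector space $V$ with an invariant nondegenerate hermitian form. The second is a formally hermitian differential operator $P$ on the associated bundle over each four-dimensional Lorentzian spin manifold. We require that $P$ commute with local isomorphisms of such manifolds, that its order be bounded, and that its coefficients be smooth functions of finitely many derivatives of the frame. The theory is either \emph{bosonic}, meaning $\varrho(-1)=1$, or \emph{fermionic}, meaning $\varrho(-1)=-1$. We put $\sigma=1$ in the first case and $\sigma=0$ in the second. Write $E^\pm$ for the retarded ($+$) and advanced ($-$) Green operators, where they exist, and $E=E^--E^+$.

As part of the definition, the theory must be an ordinary free field in Minkowski spacetime, where $P$ has a polynomial symbol $P_0(k)$:
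\begin{enumerate}
\item[(M)] $\det P_0(k)$ is a nonzero multiple of a product of factors $k^2-m^2$ with $m\ge0$, and $\ii(f,(\ii\partial_v)^\sigma Ef)\ge0$ for all test sections $f$, where $\partial_v$ is a future-directed null translation.
\end{enumerate}
The inequality is positivity of the anticommutator for fermions and positivity of energy for bosons. The theory \emph{contains a particle of mass $m>0$ and spin $s$} if the spin-$s$ representation of $SU(2)$ occurs in $\ker P_0(k)$ at a rest momentum of mass $m$. Any finite number of other particles, massive or massless, may be present.

The theory is \emph{consistent} on a spacetime if every point has a globally hyperbolic neighbourhood on which $P$ has Green operators and the quantum field has a state, which for bosons must be Hadamard. Section~\ref{sec:back} gives the precise conditions. Our main result is the following.

\begin{thm}\label{thm:main}
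Let $m>0$ and $s\in\{0,\frac12,1,\ldots\}$.
\begin{enumerate}[a)]
\item There is a linear theory that contains a particle of mass $m$ and spin $s$, and is consistent on every Ricci-flat spacetime, if and only if $s\le2$.
\item There is a linear theory that contains such a particle, and is consistent on every spacetime obeying the dominant energy condition, if and only if $s\le\frac32$.
\end{enumerate}
\end{thm}

The bounds use only arbitrarily weak plane-fronted waves, on arbitrarily small regions. Section~\ref{sec:scat} associates with such a wave a formal \emph{scattering series}, which acts on the space of all physical polarisations. Let $\ms$ be the diagonal matrix of masses on that space, and let $\Tc$ be the Einstein tensor. The bounds come from the following rigidity statement.

\begin{thm}\label{thm:rigid}
\begin{enumerate}[a)]
\item Suppose a linear theory is consistent on every Ricci-flat spacetime. Then its scattering series for a vacuum wave agrees with that of the minimally coupled operator $\Box+\ms^2$, through second order in the amplitude of the wave.
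\item Suppose it is consistent on every spacetime obeying the dominant energy condition. Then, to first order, its scattering series is that of $\Box+\ms^2+2\Rs\,\Tc^{\mu\nu}\nabla_\mu\nabla_\nu$ for a constant matrix $\Rs\ge0$. The block of $\Rs$ on a particle of mass $m$ and spin $\frac32$ equals $1/(3m^2)$ on helicities $\pm\frac12$ and vanishes on helicities $\pm\frac32$.
\end{enumerate}
\end{thm}

The argument runs as follows. A disturbance that starts after a null hypersurface cannot cross to its past. For a wave packet cut off at that hypersurface, this fact and the positivity of states give an inequality, which a minimally coupled scalar field saturates. Since vacuum waves come with both signs, every theory must saturate it at first order, and the inequality then forbids all additional local couplings at second order. On the other hand, Lorentz covariance shows that the scalar amplitude, read as an amplitude for spin $s$, has a pole of order $2s-4$ at a complex momentum where $P$ can produce none.

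Section~\ref{sec:back} fixes notation. Section~\ref{sec:scat} constructs the scattering series and derives the constraint from covariance. Section~\ref{sec:caus} proves Theorem~\ref{thm:rigid} and the bounds in Theorem~\ref{thm:main}. Section~\ref{sec:ex} shows that the Rarita--Schwinger and Fierz--Pauli fields attain them, and section~\ref{sec:conc} discusses the scope of the results.

We end with the closest earlier work. Hack and Makedonski~\cite{HM} proved a no-go theorem on general backgrounds for a family of first order spin-$3/2$ equations; it places no restriction on Einstein spacetimes. Time delays in plane-fronted waves were used to constrain cubic couplings by Camanho, Edelstein, Maldacena and Zhiboedov~\cite{CEMZ}, and for massive spin $2$ by Hinterbichler, Joyce and Rosen~\cite{HJR}. Afkhami-Jeddi, Kundu and Tajdini~\cite{AKT} argued in this way against massive spins above $2$. Their argument concerns dynamical gravity, and assumes that the eikonal phase exponentiates and must be positive. Here the metric is a fixed background, the causality constraint is derived from the existence of Green operators and states, and the obstruction in vacuum first appears at second order. The pole mentioned above is the spurious pole found by Arkani-Hamed, Huang and Huang~\cite{AHH} in the gravitational Compton amplitude. It is known that contact terms can remove it; we prove that a consistent theory has no such terms. Our polarisation frame is the light-front frame~\cite{KS}, and the chiral frame with which we compare it is that of~\cite{OS}. Lemma~\ref{lem:pole} is in the spirit of the Weinberg--Witten theorem~\cite{WW}, and the comparison of norms on half of a null plane is related to the monotonicity argument of~\cite{FLPW}.

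\section{Background on Green operators and plane-fronted waves}\label{sec:back}

\paragraph{General conventions}
Metrics have signature $({+}{-}{-}{-})$, and the sign of $\Tc$ is chosen so that $\Tc(n,n)$ is the energy density. The pairing $(f',f)$ is the integral of the fibre form and is antilinear in $f'$. A dagger denotes the corresponding adjoint, and a star denotes the adjoint for a positive definite product. Symbols are defined by the action on $e^{-\ii ky}$, where $ky=k_\mu y^\mu$, and $\hat f(k)=\int e^{\ii ky}f(y)\,\dd^4y$. Adjoints of symbols are taken at real $k$ and continued as polynomials. The Minkowski product of covectors is $k\cdot q$.

\paragraph{Green operators and states}
We use the following facts from~\cite{Baer}. The Green operators of a formally hermitian operator are unique and continuous, and satisfy $(E^\pm)^\dagger=E^\mp$. They restrict to Green operators on causally convex open subsets. By duality, right inverses of $P$ with the advanced and retarded support properties are automatically Green operators.

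For a fermionic theory, having a state means that $\ii(f,Ef)\ge0$ for all $f$. For a bosonic theory, having a Hadamard state means that
\begin{equation}
\ii(f',Ef)=\Lambda^+(f',f)-\Lambda^-(f',f),
\end{equation}
where $\Lambda^\pm$ are positive semidefinite distributional forms that annihilate the range of $P$, with $\Lambda^+$ regular at past-directed causal covectors and $\Lambda^-$ regular at future-directed ones. Here $\Lambda$ is \emph{regular} at $(y_0,k_0)$ if $\Lambda(\varphi e^{-\ii ky},\varphi e^{-\ii ky})$ decreases rapidly in a conic neighbourhood of $k_0$, for all test sections $\varphi$ supported near $y_0$. This follows from the usual Hadamard condition~\cite{Rad}. It also allows modes that travel more slowly than light, as in~\cite{FewsterHad}.

\paragraph{Plane-fronted waves}
Use coordinates $y=(u,v,x)\in\RR\times\RR\times\RR^2$. In sections~\ref{sec:back}--\ref{sec:caus}, $\nabla$ and $\Delta$ act on $x$, and $D=\ii\partial_v$. A smooth real \emph{profile} $H(u,x)$ defines the metric
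\begin{equation}
g_H=2\,\dd u\,\dd v-2H\,\dd u^2-\dd x\cdot\dd x,
\qquad\text{with}\qquad
\Box=2\partial_u\partial_v+2H\partial_v^2-\Delta,\qquad \Tc=-(\Delta H)\,\dd u^2 .
\end{equation}
Its volume measure is Lebesgue measure, $\partial_v$ is a future-directed null Killing field, and $u$ is nondecreasing along future-directed causal curves. The metric is Ricci-flat if $\Delta H=0$, and obeys the dominant energy condition if $\Delta H\le0$. We write $\Pc$ for either of these two classes of profiles, and say that the theory is \emph{consistent on $\Pc$} if it is consistent on every spacetime with the corresponding curvature property.

For $g$ near the Minkowski metric $\eta=g_0$, use the frame given by the symmetric square root of $\eta^{-1}g$. Then $P$ acts on $V$-valued functions, and depends smoothly and Poincar\'e covariantly on a finite jet of $g-\eta$. Let $P_H$ be the operator for $g_H$. It commutes with $D$, and on compact sets
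\begin{equation}
P_{\lambda H}=P_0+\lambda P_1+\lambda^2P_2+O(\lambda^3),
\end{equation}
where the coefficients of $P_1$ and $P_2$ are linear and quadratic in the derivatives of $H$.

In inertial coordinates $(t,\vec y)$, let $\Oc_\delta=\{|t|+\frac12|\vec y|<\delta\}$. This is a causal diamond for a metric with wider cones than $\eta$. If $|H|$ is small on $\Oc_1$, then all such diamonds inside $\Oc_1$, and their translates inside $\Oc_1$, are causally convex and globally hyperbolic for $g_H$. Where $P_H$ has Green operators, set
\begin{equation}
Q_H(f',f)=\ii(f',D^\sigma Ef).
\end{equation}
Uniqueness shows that $E$ commutes with small translations in $v$. Hence $Q_H$ is hermitian and $D$ is symmetric for it. Moreover, $Q_H$ annihilates the range of $P_H$, vanishes on pairs with causally disjoint supports, and depends only on $H$ in a causally convex neighbourhood of the supports.

\paragraph{Lorentz transformations}
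Write $k=(k_u,k_v,k_\perp)$, and let $z,\tilde z$ be the two combinations $k_{x^1}\pm\ii k_{x^2}$. Put
\begin{equation}
\underline k=\begin{pmatrix}k_v&\tilde z\\ z&2k_u\end{pmatrix},\qquad \det\underline k=k^2,\qquad
\ns(t)=\begin{pmatrix}1&0\\ t&1\end{pmatrix}.
\end{equation}
An element $A\in SL(2,\CC)$ acts by $\underline k\mapsto A\underline kA^*$. Let $\mathcal B$ be the group of matrices $\ns(t)\diag(\alpha,\alpha^{-1})$ with $\alpha>0$. Such a matrix multiplies $k_v$ by $\alpha^2$ and the covector $\dd u$ by $\alpha^{-2}$, and it preserves $q_\perp$ whenever $q_v=0$. For $k_v>0$, the unique element of $\mathcal B$ carrying $(k_v,z)=(1,0)$ to a given pair $(k_v,z)$ is
\begin{equation}
\mathsf a(k)=\ns(z/k_v)\diag(k_v^{1/2},k_v^{-1/2}).
\end{equation}
It satisfies $\mathsf a(Ak)=A\,\mathsf a(k)$ for $A\in\mathcal B$.

\section{Scattering of physical polarisations}\label{sec:scat}

This section is algebraic and uses only covariance and condition (M).

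\subsection{A polarisation frame in Minkowski spacetime}

For each mass $m\ge0$ in (M), let $\underline{p_m}=\diag(1,m^2)$ and choose an isomorphism $\iota_m:\CC^{r_m}\to\ker P_0(p_m)$. Fix a large integer $n$, put $\nu=n+(1-\sigma)/2$, and define
\begin{equation}
W_m(k)=k_v^\nu\,\varrho(\mathsf a(k))\,\iota_m .
\end{equation}
The boost in $\mathsf a(k)$ has weights in $\nu+\mathbb Z$, so $W_m$ is a polynomial in $(k_v,k_\perp)$ for large $n$. Collect the $W_m$ into one map $W(k):\CC^r\to V$, and let $\ms$ be the diagonal matrix of masses on $\CC^r$. Put
\begin{equation}
K=\Box_\eta+\ms^2=-2\ii D(\partial_u+\ii\Omega),\qquad \Omega=\tfrac12(\ms^2-\Delta)D^{-1},\qquad U(u)=e^{-\ii u\Omega}.
\end{equation}
The operators $U(u)$ form a unitary group on $L^2(\RR_v\times\RR^2_x;\CC^r)$, whose product we write as $\langle\cdot,\cdot\rangle$.

\begin{lemma}\label{lem:mink}
The maps $\iota_m$ can be chosen so that the following hold.
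\begin{enumerate}[a)]
\item $P_0W=FK$ for a matrix polynomial $F(k)$.
\item For $\CC^r$-valued test functions,
\begin{equation}\label{eq:Q0}
Q_0(Ff',Ff)=\tfrac12\Big\langle\int U(-u)D^nf'(u)\,\dd u,\int U(-u)D^nf(u)\,\dd u\Big\rangle .
\end{equation}
\item $P_0^{-1}=k_v^{-2\nu}WK^{-1}W^\dagger+G$, where $G$ is a polynomial in $k$ and $k_v^{-1}$.
\item For $m>0$, $\CC^{r_m}$ is an orthogonal sum of \emph{multiplets} $\mathrm{Sym}^{2s}\CC^2$, one for each particle of mass $m$. On a multiplet, $W=k_v^\nu\varrho(A(k))\iota$, where $\iota$ intertwines the actions of $SU(2)$ and $A(k)=\mathsf a(k)\diag(m^{-1/2},m^{1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By covariance, $P_0W_m$ vanishes on the forward mass shell. It is therefore divisible by the irreducible polynomial $K_m=m^2-k^2$, which gives (a).

Differentiate $W_m^\dagger P_0W_m=K_mW_m^\dagger F_m$ with respect to $k_u$ and use covariance under $\mathcal B$. On the shell this gives
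\begin{equation}
W_m^\dagger F_m=k_v^{2\nu}c_m,\qquad c_m=-\tfrac12\iota_m^\dagger(\partial_{k_u}P_0)(p_m)\iota_m .
\end{equation}
For $m'\ne m$, the identity $K_{m'}F_{m'}^\dagger W_m=W_{m'}^\dagger F_mK_m$ shows that $F_{m'}^\dagger W_m=0$ on the shell of mass $m$. Uniqueness of Green operators gives $EF=WE_K$, where $\ii E_K$ has symbol $2\pi\,\mathrm{sgn}(k_v)\delta(k^2-\ms^2)$. Integrating over $k_u$ yields~\eqref{eq:Q0}, with the matrix $\bigoplus_m c_m$ inserted in the product.

Condition (M) now implies $c_m\ge0$. If $c_me=0$, the Cauchy--Schwarz inequality for $Q_0$ gives $D^\sigma W_me\,E_{K_m}f=0$ for all scalar $f$. As $W_m$ is injective on the forward shell, $e=0$. So $c_m>0$, and we may normalise $\iota_m$ to make $c_m=1$. This proves (b).

Since $\partial_{k_u}P_0$ is nondegenerate on the kernel of the hermitian matrix $P_0$, the inverse $P_0^{-1}$ has a simple pole at the forward shell, with polar part $k_v^{-2\nu}W_mW_m^\dagger/K_m$. Thus no factor $K_m$ remains in the denominator of $G$, which proves (c).

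Finally, derivatives of $P_0$ tangent to the shell vanish when compressed to its kernel. For $m>0$, the form $c_m$ is therefore a multiple of the compressed derivative along $p_m$, and so it is invariant under the stabiliser of $p_m$. Decomposing into irreducibles gives (d).
\end{proof}

\subsection{The scattering series}

Let $H$ have compact support in $u$. We solve the field equation as a formal series in $\lambda$ and $D^{-1}$. Let $\mathcal L$ be the space of series $\sum_{a\le a_0}A_aD^a$, where each $A_a$ is a matrix differential operator in $x$ with coefficients smooth in $(u,x)$. These series will later be applied to functions of $(v,x)$. Polynomials in $\partial_u$, $\nabla$, $D^{\pm1}$ and the derivatives of $H$ act on $\mathcal L$ from the left, and we call them \emph{local operators}.

Expanding the exponential makes $U$ an element of $\mathcal L$ with $KU=0$. On series that vanish for $u\ll0$, the operator $K$ has the inverse
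\begin{equation}
(K_+^{-1}A)(u)=\tfrac{\ii}{2}D^{-1}U(u)\int_{-\infty}^uU(-u')A(u')\,\dd u' .
\end{equation}
Let $\Gamma_1,\Gamma_2$ be local operators that vanish outside the support of $H$. Modulo $\lambda^3$, the solution of $(K+\lambda\Gamma_1+\lambda^2\Gamma_2)\phi=0$ that equals $U$ before the wave is
\begin{equation}\label{eq:born}
\phi=U-\lambda K_+^{-1}\Gamma_1U+\lambda^2K_+^{-1}(\Gamma_1K_+^{-1}\Gamma_1-\Gamma_2)U .
\end{equation}
After the wave, $\phi=U\Ss$ with $\Ss=1+\lambda\Ss_1+\lambda^2\Ss_2$ independent of $u$. We call $\Ss$ the \emph{scattering series} of $K+\lambda\Gamma_1+\lambda^2\Gamma_2$. The minimally coupled operator is $K-2\lambda HD^2$, and its scattering series will be denoted $\Ss^0$.

The scattering series of the theory is defined by taking
\begin{equation}
\Gamma_1=D^{-2\nu}W^\dagger P_1W,\qquad \Gamma_2=D^{-2\nu}W^\dagger(P_2-P_1GP_1)W .
\end{equation}
By Lemma~\ref{lem:mink}, $WD^{-2\nu}K_+^{-1}W^\dagger+G$ is a right inverse of $P_0$. The Born series formed with this inverse, starting from $WU$, gives $\Phi\in\mathcal L[\lambda]$ such that
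\begin{equation}\label{eq:Phi}
(P_0+\lambda P_1+\lambda^2P_2)\Phi=0\pmod{\lambda^3},\qquad \Phi=W\phi\quad\text{before and after the wave}.
\end{equation}

We next pass to symbols. Take $H=t_1e^{-\ii q_1y}+t_2e^{-\ii q_2y}$ with $q_{1v}=q_{2v}=0$. The \emph{polarised symbol} of an operator quadratic in $H$ is the coefficient of $t_1t_2$ in its symbol. Let $P_1(q;k)$ be the symbol of $P_1$ for $H=e^{-\ii qy}$, let $P_2(q_1,q_2;k)$ be the polarised symbol of $P_2$, and put
\begin{equation}
\Ac_1=P_1(q;k),\qquad
\Ac_2=P_2(q_1,q_2;k)-\sum P_1(q_b;k+q_a)P_0(k+q_a)^{-1}P_1(q_a;k).
\end{equation}
Here and below, the sum is over $(a,b)=(1,2),(2,1)$. With $k'=k+q$ or $k'=k+q_1+q_2$, respectively, the \emph{amplitudes} are
\begin{equation}
T_N=k_v^{-2\nu}W(k')^\dagger\Ac_NW(k),\qquad N=1,2 .
\end{equation}
Each entry is evaluated with $k$ and $k'$ on the mass shells of its column and row.

\begin{lemma}\label{lem:eff}
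There are matrix polynomials $\Ms$ and $\cs$ such that
\begin{equation}\label{eq:T12}
T_1=-2k_v^2\,\Ms(q_\perp),\qquad
T_2=k_v^4\Big(\cs(q_{1\perp},q_{2\perp},k\cdot q_1)-4\sum\Ms(q_{b\perp})K(k+q_a)^{-1}\Ms(q_{a\perp})\Big).
\end{equation}
The scattering series of the theory is that of
\begin{equation}\label{eq:eff}
K-2\lambda\Ms_HD^2+\lambda^2C_H .
\end{equation}
Here $\Ms_H=\Ms(\ii\nabla)H$ is a hermitian matrix function, and $C_H$ is a local operator, quadratic in $H$, whose polarisation may be represented by the symbol $k_v^4\cs(q_{1\perp},q_{2\perp},k\cdot q_1)$.
\end{lemma}

\begin{proof}
An element of $\mathcal B$ acting on all momenta conjugates $\Ac_N$ by its representative under $\varrho$, and multiplies it by $\alpha^{4N}$. Hence $k_v^{-2N}T_N$ is invariant under $\mathcal B$. Moving $k$ to $k_v=1$, $k_\perp=0$ gives the formula for $T_1$. Hermiticity of $\Ms_H$ follows from that of $P_1$.

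The on-shell symbol of $\Gamma_1$ is $T_1$. Since $K(k)$ is linear in $k_u$ with invertible coefficient $-2k_v$, polynomial division in $k_u$ and $k_u'$ gives
\begin{equation}
\Gamma_1=\gamma+KA+A'K,\qquad \gamma=-2\Ms_HD^2,
\end{equation}
with local operators $A,A'$ linear in $H$. After the wave, $K_+^{-1}(KA+A'K)U=0$. Substitution in~\eqref{eq:born} therefore shows that $\Ss$ is the scattering series of $K+\lambda\gamma+\lambda^2C'$, where
\begin{equation}
C'=\Gamma_2-\gamma A-A'\gamma-A'KA .
\end{equation}
The same substitution in symbols, with Lemma~\ref{lem:mink}(c), shows that $T_2$ is the on-shell polarised symbol of $C'$ minus $\sum\gamma(q_b)K(k+q_a)^{-1}\gamma(q_a)$.

It follows that the on-shell polarised symbol of $C'$, divided by $k_v^4$, is invariant under $\mathcal B$. It is a polynomial in $k_v^{\pm1}$, $k_\perp$, $q_{1\perp}$, $q_{2\perp}$ and $q_{1u}$. At $k_v=1$, $k_\perp=0$ we have $q_{1u}=k\cdot q_1$, so it has the form $\cs(q_{1\perp},q_{2\perp},k\cdot q_1)$. A second division by $K$ on each side replaces $C'$ by $C_H$ without changing $\Ss$.
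\end{proof}

\subsection{A constraint from covariance}

The frame $W$ degenerates at $k_v=0$, while $\Ac_N$ has no singularity there. To exploit this, fix a multiplet of mass $m>0$ and spin $s$, and nonzero complex numbers $z,z'$. Consider the complex on-shell momenta
\begin{equation}\label{eq:kin}
\underline k=\begin{pmatrix}k_v&-m^2/z\\ z&0\end{pmatrix},\qquad
\underline k'=\begin{pmatrix}k_v&-m^2/z'\\ z'&0\end{pmatrix},\qquad \zeta_0=-\frac{z'}{z},
\end{equation}
with $k_v$ variable. For $N=1$, the transfer $q=k'-k$ has
\begin{equation}\label{eq:q2}
q_\perp^2=-m^2(1+\zeta_0)^2/\zeta_0 .
\end{equation}
For $N=2$, let $\underline{q_1}$ and $\underline{q_2}$ be the lower and upper triangular parts of $\underline k'-\underline k$. Then
\begin{equation}\label{eq:kin2}
q_{1\perp}^2=q_{2\perp}^2=0,\qquad (k+q_1)^2=-m^2\zeta_0,\qquad (k+q_2)^2=-m^2/\zeta_0 .
\end{equation}
In this case we choose $\zeta_0$ so that neither of the last two numbers is a squared mass.

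\begin{lemma}\label{lem:pole}
Suppose that, at these momenta, the block of $T_N$ on the multiplet is $k_v^{2N}$ times a diagonal matrix independent of $k_v$. Let $X_a$ be the eigenvalue of that matrix on $e_1^ae_2^{2s-a}\in\mathrm{Sym}^{2s}\CC^2$. Then
\begin{equation}
X(\zeta)=\sum_{a=0}^{2s}\binom{2s}{a}X_a\zeta^a
\end{equation}
vanishes to order at least $2s-2N$ at $\zeta_0$.
\end{lemma}

\begin{proof}
Write $\varrho(A)=\tilde\varrho(A,(A^*)^{-1})$, where $\tilde\varrho$ is a holomorphic representation of $SL(2,\CC)\times SL(2,\CC)$. Let $d$ be the holomorphic representation on $\mathrm{Sym}^{2s}\CC^2$. The relations $\tilde\varrho(A,A)\iota=\iota\,d(A)$ and $\iota^\dagger\tilde\varrho(A,A)=d(A)\iota^\dagger$ hold on $SU(2)$, and hence for all $A$. For real forward momenta, $A(k)A(k)^*=\underline k/m$. Therefore the block of $T_N$ satisfies
\begin{equation}\label{eq:chiral}
d(A(k'))\,T_N\,d(A(k))^{-1}=\iota^\dagger\tilde\varrho(1,\underline k'/m)\,\Ac_N\,\tilde\varrho(1,m\underline k^{-1})\,\iota .
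\end{equation}
Both sides are rational in the free parameters $k_v$, $k_\perp$, $k_\perp'$ and, if $N=2$, $q_{1u}$ and $q_{1\perp}$. So the identity holds at complex momenta as well.

On the family~\eqref{eq:kin}, the right-hand side is a polynomial in $k_v$. Indeed, $\det\underline k=m^2$, and the only other denominators are $\det P_0(k+q_a)$, which are nonzero constants by~\eqref{eq:kin2} and (M). Since $T_N$ is diagonal, the left-hand side is $d(\ns(z'/k_v))\,T_N\,d(\ns(-z/k_v))$. Its matrix element between $(1,1)^{\otimes 2s}$ and $(1,0)^{\otimes2s}$ is
\begin{equation}
k_v^{2N}\sum_a\binom{2s}{a}X_a\Big(1+\frac{z'}{k_v}\Big)^a\Big(-\frac{z}{k_v}\Big)^{2s-a}
=(-z)^{2s}\,k_v^{2N-2s}\,X\Big(\zeta_0-\frac{k_v}{z}\Big).
\end{equation}
Regularity at $k_v=0$ gives the result.
\end{proof}

\section{Causality and positivity}\label{sec:caus}

\subsection{Uniform estimates}

Consistency is a qualitative assumption on each spacetime separately. We first turn it into estimates that are uniform over weak waves. For $j,l\in\mathbb N$, let $\mathcal C_j$ be the double cone $|k_u|+|k_\perp|\le|k_v|/j$. With $\langle k\rangle=1+|k|$, define
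\begin{equation}
|f|_{l,j}=\sup_{k\in\mathcal C_j}\langle k\rangle^{-l}|\hat f(k)|+\sup_{k\notin\mathcal C_j}\langle k\rangle^{j}|\hat f(k)| .
\end{equation}
This norm is translation invariant and, up to a factor of two, increases with $j$. The estimates we need are
\begin{equation}\label{eq:est}
|Q_H(f',f)|\le j\,\|f'\|_{C^j}\|f\|_{C^j},\qquad Q_H(f,f)\ge-j\,|f|_{l,j}^2 .
\end{equation}
The second is a quantum energy inequality, and its proof follows the method of~\cite{FewsterQEI}.

\begin{lemma}\label{lem:qei}
Let $H$ be a profile defined near the origin, with $H(0)=0$, and suppose the theory is consistent for $g_H$. Given $l$, there is a neighbourhood of the origin on which $P_H$ has Green operators and~\eqref{eq:est} holds for all large $j$.
\end{lemma}

\begin{proof}
The first estimate holds because $Q_H$ is a distribution. The second is trivial for fermions.

For bosons, choose a real even test function $\alpha(v)$ of small support with $\int\hat\alpha^2=1$, and put $A_t=\hat\alpha(D-t)$. These are convolutions in $v$ with small support, and $D=\int t\,A_t^*A_t\,\dd t$. For $f$ supported near the origin, it follows that
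\begin{equation}
Q_H(f,f)=\int t\,(\Lambda^+-\Lambda^-)(A_tf,A_tf)\,\dd t
\ge-\int_0^\infty t\big(\Lambda^-(A_tf,A_tf)+\Lambda^+(A_{-t}f,A_{-t}f)\big)\,\dd t .
\end{equation}
Fourier inversion and the triangle inequality for the seminorm defined by $\Lambda^-$ give
\begin{equation}
\Lambda^-(A_tf,A_tf)^{1/2}\le\int|\hat\alpha(k_v-t)|\,|\hat f(k)|\,w(k)\,\dd^4k ,
\end{equation}
where $w$ is polynomially bounded. Since $\dd v$ is future-directed and null at the origin, $w$ decreases rapidly on $\mathcal C_j\cap\{k_v>0\}$ for large $j$.

On that set, and outside $\mathcal C_j$, use $|\hat\alpha(k_v-t)|\le C\langle t\rangle^{-2}\langle k\rangle^2$. On $\mathcal C_j\cap\{k_v\le0\}$, the factor $\hat\alpha(k_v-t)$ decreases rapidly in $t+|k|$. For one sufficiently large $j$, the integral is thus at most $C\langle t\rangle^{-2}|f|_{l,j}$. The term in $\Lambda^+$ is treated in the same way. Integrating over $t$ and then increasing $j$ proves the estimate.
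\end{proof}

The next proof uses a device familiar from Peetre's theorem: a sequence of counterexamples is placed in a single spacetime.

\begin{lemma}\label{lem:unif}
Suppose the theory is consistent on $\Pc$. For every $l$ there are $j$ and $\delta>0$ with the following property. If $H\in\Pc$ and $\|H\|_{C^j(\Oc_1)}\le\delta$, then $P_H$ has Green operators on $\Oc_\delta$, and~\eqref{eq:est} holds for all test sections supported there.
\end{lemma}

\begin{proof}
Suppose not. For $j\ge4$, choose a cutoff $\theta_j(u)\ge0$ that is supported in $|u|<2^{-j-2}$ and equals $1$ near $0$. Choose $\delta_j$ so small that $\theta_j=1$ on $\Oc_{\delta_j}$, and that $\|H\|_{C^j(\Oc_1)}\le\delta_j$ implies $\|\theta_jH\|_{C^j(\Oc_1)}\le10^{-j}$. Let $H_j$ be a counterexample for $(j,\delta_j)$. Then
\begin{equation}
H_\infty(u,x)=\sum_j(\theta_jH_j)(u-2^{-j},x)
\end{equation}
is smooth and small on $\Oc_{1/2}$, and vanishes at the origin. It satisfies the same condition on $\Delta H$ as the $H_j$, so Lemma~\ref{lem:qei} applies to it. For large $j$, the neighbourhood provided by that lemma contains a causally convex translate of $(\Oc_{\delta_j},g_{H_j})$. Restricting the Green operators and the estimates to this translate contradicts the choice of $H_j$.
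\end{proof}

\subsection{Constraints on the scattering series}

The following is the main analytic result.

\begin{prop}\label{prop:key}
Suppose the theory is consistent on $\Pc$. There is $\ell>0$ with the following property. Let $H\in\Pc$ be supported in $|u|<\ell$, let $N\in\{1,2\}$, and suppose that
\begin{equation}\label{eq:hyp}
\Ss-\Ss^0=\lambda^N\big(B(x)D^d+\text{lower powers of }D\big)\pmod{\lambda^{N+1}},
\end{equation}
where $d\ge1$ and $B$ is a matrix-valued function.
\begin{enumerate}[a)]
\item If $d=1$ and $-\ii B$ is hermitian, then $-\ii B(0)\ge0$.
\item If $d\ge2$, then $B(0)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $L$ be a large integer. Call $Z$ \emph{admissible} if $Z=\partial_v^L\xi$, where $\xi\in C_0^\infty(\RR\times\{|x|<\ell\};\CC^r)$ vanishes to order $L$ at $v=0$. Let $\Pi$ be multiplication by the indicator function of $\{v<0\}$. For $0\le a\le L$, the function $D^{-a}Z$ has compact support, and $D^{-a}\Pi Z=\Pi D^{-a}Z$. We will show that every admissible $Z$ satisfies
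\begin{equation}\label{eq:claim}
I(Z):=\Real\int_{v<0}Z^*BD^dZ\,\dd v\,\dd^2x\le0 .
\end{equation}

\emph{Step 1: parameters.} Put $Z_b(v,x)=Z(bv,x)$ and $\lambda=b^{-p}$, and let $b\to\infty$. We apply a formal series to $Z_b$ after discarding the powers of $D$ below $-3p$. Let $j_0$ be the integer given by Lemma~\ref{lem:unif} for $l=0$. Errors will be measured in $L^2$, or in the $C^i$ norm with $i=2j_0+\ord F+1$.

We write $O_*(\varepsilon)$ for a quantity bounded by $Cb^\kappa\varepsilon$, where the exponent $\kappa$ depends only on the theory. The constant $C$ may depend on $p$, $\ell$, $H$ and $Z$. The highest power of $D$ in each series below is bounded in terms of the theory, and $b^{-3p}=\lambda^3$. Hence a formal identity modulo $\lambda^3$, applied to $Z_b$, holds up to $O_*(\lambda^3)$. Only finitely many such identities occur, so one $\kappa$ serves for all of them.

Fix an integer $p>2\kappa$, so that $O_*(\lambda^{1/2})\to0$. Next, apply Lemma~\ref{lem:unif} with $l=2p+\ord F$, obtaining $j$ and $\delta$. Decrease $\delta$ so that it also serves for $j_0$. Choose $\ell$ so that the box $|u|,|v|,|x|\le2\ell$ lies in $\Oc_\delta$. Finally, take $L$ larger than every negative power of $D$ used below. For large $b$, both estimates apply to $Q:=Q_{\lambda H}$ on $\Oc_\delta$.

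\emph{Step 2: a scalar wave cut off at its front.} Define
\begin{equation}
\Theta_1=\int_{-\infty}^uH\,\dd u',\qquad \Theta_2=-\tfrac12\int_{-\infty}^u|\nabla\Theta_1|^2\,\dd u',\qquad
\Theta=\lambda\Theta_1+\lambda^2\Theta_2-\lambda^{5/2}u,\qquad \tau=v-\Theta .
\end{equation}
Then
\begin{equation}
\epsilon:=g_{\lambda H}^{-1}(\dd\tau,\dd\tau)=2\lambda H-2\partial_u\Theta-|\nabla\Theta|^2=2\lambda^{5/2}+O(\lambda^3).
\end{equation}
Thus $\tau$ increases strictly along future-directed causal curves in $\Oc_\delta$. In the coordinates $(u,\tau,x)$, the minimally coupled operator is
\begin{equation}\label{eq:adapt}
-2\ii D(\partial_u+Y+\ii\Omega)-\epsilon D^2,\qquad Y=\nabla\Theta\cdot\nabla+\tfrac12\Delta\Theta .
\end{equation}
Let $\tilde U\in\mathcal L[\lambda]$ solve $(\partial_u+Y+\ii\Omega)\tilde U=0$ modulo $\lambda^3$, with $\tilde U=U$ before the wave. It contains no positive powers of $D$, so it commutes with $\Pi$ on admissible functions. Put
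\begin{equation}
\psi=(\tilde UZ_b)(u,\tau,x),\qquad \psi_-=(\tilde U\Pi Z_b)(u,\tau,x).
\end{equation}
So $\psi_-$ is the part of $\psi$ in $\{\tau<0\}$. Both $Y$ and $\ii\Omega$ are antisymmetric. Hence there is a number $\mathcal E$, independent of $u$, such that
\begin{equation}\label{eq:cons}
\|\psi_-(u)\|^2=\mathcal E+O_*(\lambda^3),\qquad |u|\le2\ell .
\end{equation}
Now expand the shift $v\mapsto v-\Theta$ in $\lambda$. By~\eqref{eq:adapt}, $\psi$ agrees up to $O_*(\lambda^{5/2})$ with the minimally coupled solution~\eqref{eq:born} applied to $Z_b$. To this accuracy, $\psi=UZ_b$ before the wave and $\psi=U\Ss^0Z_b$ after it.

\emph{Step 3: an upper bound.} Choose nonnegative test functions $\rho_\inn(u)$ and $\rho_\out(u)$ of unit integral, supported in $(-2\ell,-\ell)$ and $(\ell,2\ell)$. For $\bullet\in\{\inn,\out\}$, write $[\chi]_\bullet=\sqrt2\,F(\rho_\bullet D^{-n}\chi)$. The parts of $\Oc_\delta$ before and after the wave are flat and causally convex. So~\eqref{eq:Q0} gives
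\begin{equation}\label{eq:flat}
Q([\chi']_\bullet,[\chi]_\bullet)=\Big\langle\int\rho_\bullet(u)U(-u)\chi'(u)\,\dd u,\int\rho_\bullet(u)U(-u)\chi(u)\,\dd u\Big\rangle .
\end{equation}
We will evaluate $Q$ on
\begin{equation}
f=[\psi_-]_\inn-[\psi_-]_\out .
\end{equation}
This section is not smooth at $\tau=0$. We therefore convolve all test sections in $v$ with an approximate identity. The bounds below are uniform in its width, which tends to zero at fixed $b$, and we omit it from the notation.

By~\eqref{eq:cons}, \eqref{eq:flat} and the triangle inequality, each diagonal term in $Q(f,f)$ is at most $\mathcal E+O_*(\lambda^3)$. For the cross term we use causality. The section $[\psi-\psi_-]_\inn$ is supported in $\{\tau\ge0,\,u<-\ell\}$, while $[\psi_-]_\out$ is supported in $\{\tau\le0,\,u>\ell\}$. By the monotonicity of $u$ and $\tau$, these compact supports are causally disjoint, and so are small neighbourhoods of them. Thus
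\begin{equation}\label{eq:causal}
Q([\psi_-]_\out,[\psi_-]_\inn)=Q([\psi_-]_\out,[\psi]_\inn).
\end{equation}

Let $\theta(u)$ be the test function with $\theta'=\rho_\inn-\rho_\out$, and put $w=\frac{\ii}{\sqrt2}\theta\,\Phi D^{-n-1}Z_b$. Use~\eqref{eq:Phi}, the identity $P_0W=FK$, and $[K,\theta]=-2\ii\theta'D$. They give
\begin{equation}\label{eq:move}
[\psi]_\inn=[\chi]_\out+P_{\lambda H}w+e,\qquad \chi=U\Ss Z_b,\qquad e=O_*(\lambda^{5/2}).
\end{equation}
The term $P_{\lambda H}w$ does not contribute to $Q$. To estimate the contribution of $e$, let $a=j_0+\ord F+1$ and write $[\psi_-]_\out=D^a[D^{-a}\psi_-]_\out$. The section $[D^{-a}\psi_-]_\out$ is $O_*(1)$ in $C^{j_0}$. Moving $D^a$ onto $e$ and using the first estimate in~\eqref{eq:est} gives $Q([\psi_-]_\out,e)=O_*(\lambda^{5/2})$.

In $L^2$, the vector $U(-u)\chi(u)$ is independent of $u$ up to $O_*(\lambda^3)$. Combining~\eqref{eq:flat}, \eqref{eq:causal} and~\eqref{eq:move}, we find
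\begin{equation}
Q([\psi_-]_\out,[\psi_-]_\inn)=\int\rho_\out(u)\langle\psi_-(u),\chi(u)\rangle\,\dd u+O_*(\lambda^{5/2}).
\end{equation}
By~\eqref{eq:hyp} and Step 2, after the wave we have
\begin{equation}
\chi=\psi+\lambda^NU(BD^d+\cdots)Z_b+O_*(\lambda^{N+1/2}).
\end{equation}
Also $\langle\psi_-,\psi\rangle=\|\psi_-\|^2$, and both $U$ and $\tilde U$ equal $1$ at leading order in $\lambda$ and $D^{-1}$. Rescaling $v$ in the remaining term gives
\begin{equation}\label{eq:upper}
Q(f,f)\le-2\lambda^Nb^{d-1}\big(I(Z)+o(1)\big).
\end{equation}

\emph{Step 4: a lower bound.} Write $f=D^{2p}Ff'$, where $f'=\sqrt2(\rho_\inn-\rho_\out)D^{-n-2p}\psi_-$. In the coordinates $(u,\tau,x)$, the function $b^{2p}f'$ and each of its derivatives in $(u,x)$ are bounded uniformly in $b$. In particular, $|\hat f'|\le Cb^{-2p}$.

Outside $\mathcal C_j$, the phase $k_uu+k_v(\tau+\Theta)+k_\perp x$ has a gradient in $(u,x)$ of size comparable to $|k|$, because the derivatives of $\Theta$ are $O(\lambda)$. Integration by parts shows that $b^{2p}\hat f'$ decreases rapidly there, uniformly in $b$. By the choice of $l$, we obtain $|f|_{l,j}\le Cb^{-2p}=C\lambda^2$. The second estimate in~\eqref{eq:est} then gives $Q(f,f)\ge-C\lambda^4$. Comparison with~\eqref{eq:upper} proves~\eqref{eq:claim}.

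\emph{Step 5: conclusion.} Any one derivative $\partial_v^aZ|_{v=0}$, $a\ge0$, of an admissible function can be prescribed as an arbitrary test function in $|x|<\ell$. In case (a),
\begin{equation}
I(Z)=-\tfrac12\int Z^*(-\ii B)Z\big|_{v=0}\,\dd^2x ,
\end{equation}
so $-\ii B(0)\ge0$. In case (b), let $Z$ and $Z'$ be admissible and let $t\in\CC$. As $c\to\infty$,
\begin{equation}
I\big(Z+t\,c^{(1-d)/2}Z'_c\big)=c^{(d-1)/2}\Big(\Real\Big[t\,\ii^d\int Z^*B\,\partial_v^{d-1}Z'\big|_{v=0}\,\dd^2x\Big]+o(1)\Big).
\end{equation}
This is nonpositive for every $t$, so the integral vanishes. Hence $B(0)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid} and the bounds in Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}(a)]
Take $H=\chi(u)h(x)$, where $\chi\ge0$ is supported in $|u|<\ell$ and has unit integral. By Lemma~\ref{lem:eff},
\begin{equation}\label{eq:first}
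\Ss_1-\Ss_1^0=\ii\big(\Ms(\ii\nabla)h-h\big)D+\text{lower powers of }D .
\end{equation}
If $h$ is harmonic, Proposition~\ref{prop:key}(a) applies to both $h$ and $-h$. So $\Ms(\ii\nabla)h-h$ vanishes at the origin. By linearity, this holds for $h=(x^1\pm\ii x^2)^a$ with any $a\ge0$. Thus $\Ms-1$ vanishes on the two complex lines $q_\perp^2=0$, and
\begin{equation}\label{eq:MR}
\Ms(q_\perp)=1+q_\perp^2\,\Rs(q_\perp)
\end{equation}
for a matrix polynomial $\Rs$. For every vacuum profile it follows that $\Ms_H=H$, and so
\begin{equation}\label{eq:second}
\Ss_1=\Ss_1^0,\qquad \Ss_2-\Ss_2^0=-\tfrac{\ii}{2}D^{-1}\int U(-u)\,C_H\,U(u)\,\dd u .
\end{equation}

Write $\cs=\sum_a\cs_a(q_{1\perp},q_{2\perp})(k\cdot q_1)^a$, and let $\mathcal N$ be the complex set $q_{1\perp}^2=q_{2\perp}^2=0$. A polynomial vanishes on $\mathcal N$ if and only if the associated bidifferential operator annihilates all pairs of harmonic polynomials at the origin. In that case it annihilates all pairs of harmonic functions.

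Suppose some $\cs_a$ is not zero on $\mathcal N$, and let $a$ be the largest such index. The higher terms do not contribute to $C_H$ for vacuum profiles. Since $k\cdot q_1=k_vq_{1u}-k_\perp\cdot q_{1\perp}$, equation~\eqref{eq:second} has the form~\eqref{eq:hyp} with $N=2$ and $d=a+3$. The function $B$ is quadratic in $H$. Its polarisation on $H_i=\chi_i(u)h_i(x)$ is
\begin{equation}
-\frac{\ii}{2}\int\chi_2\,(\ii\partial_u)^a\chi_1\,\dd u\;\;\cs_a(\ii\nabla_1,\ii\nabla_2)\,h_1(x_1)h_2(x_2)\big|_{x_1=x_2=x}.
\end{equation}
Vacuum profiles form a vector space, so Proposition~\ref{prop:key}(b) shows that this expression vanishes at $x=0$. Choose $\chi_1,\chi_2$ supported in $|u|<\ell$ so that the integral is nonzero. Then $\cs_a$ vanishes on $\mathcal N$, which is a contradiction. Therefore
\begin{equation}\label{eq:czero}
\cs(q_{1\perp},q_{2\perp},\,\cdot\,)=0\quad\text{on }\mathcal N ,
\end{equation}
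and $\Ss_2=\Ss_2^0$ for all vacuum profiles.
\end{proof}

\begin{proof}[Proof of the bound in Theorem~\ref{thm:main}(a)]
Fix a multiplet of mass $m>0$ and spin $s$, and use the momenta~\eqref{eq:kin}--\eqref{eq:kin2}, for which $\zeta_0\ne-1$. By~\eqref{eq:T12}, \eqref{eq:MR} and~\eqref{eq:czero}, the block of $T_2$ on the multiplet is the identity matrix times
\begin{equation}
-4k_v^4\Big(\frac1{m^2(1+\zeta_0)}+\frac1{m^2(1+\zeta_0^{-1})}\Big)=-\frac{4k_v^4}{m^2}.
\end{equation}
The polynomial in Lemma~\ref{lem:pole} is then $-4m^{-2}(1+\zeta)^{2s}$. It does not vanish at $\zeta_0$, so $2s-4\le0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}(b) and the bound in Theorem~\ref{thm:main}(b)]
Equation~\eqref{eq:MR} still holds. Given a test function $\rho\ge0$ on $\RR^2$, solve $-\Delta h=\rho$. By~\eqref{eq:first} and Proposition~\ref{prop:key}(a), the matrix $(\Rs(\ii\nabla)\rho)(0)$ is nonnegative. A positive distribution has order zero, so $\Rs$ is a constant nonnegative matrix. Hence $\Ms_H=H+\Rs\,\Tc_{uu}$, and~\eqref{eq:eff} takes the stated form at first order.

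Fix a multiplet of mass $m>0$ and spin $s\ge\frac32$. The block of $\Rs$ commutes with rotations of the $x$-plane, so it is diagonal, with entries $R_a$. Put $R(\zeta)=m^2\sum_a\binom{2s}{a}R_a\zeta^a$. By~\eqref{eq:q2}, the polynomial in Lemma~\ref{lem:pole} for $N=1$ is
\begin{equation}
X(\zeta)=-2\Big((1+\zeta)^{2s}-\frac{(1+\zeta_0)^2}{\zeta_0}R(\zeta)\Big).
\end{equation}
It vanishes at $\zeta_0$ for every $\zeta_0\ne0$. This forces $R(\zeta)=\zeta(1+\zeta)^{2s-2}$, and then
\begin{equation}
X(\zeta)=-2(1+\zeta)^{2s-2}(\zeta-\zeta_0)(\zeta-\zeta_0^{-1}).
\end{equation}
For $\zeta_0\ne\pm1$ the zero at $\zeta_0$ is simple, so $2s-2\le1$. Thus $s=\frac32$ and $R(\zeta)=\zeta+\zeta^2$. This gives $R_1=R_2=1/(3m^2)$ and $R_0=R_3=0$.
\end{proof}

\section{The Rarita--Schwinger and Fierz--Pauli fields}\label{sec:ex}

The Klein--Gordon, Dirac and Proca fields are consistent on all spacetimes~\cite{BaerGinoux,FewsterHad}. To finish the proof of Theorem~\ref{thm:main}, we treat spins $\frac32$ and $2$. The operators below are the standard ones, and their Minkowski theories are well known to satisfy (M) and to have the stated particle content. In this section $\nabla$ is the Levi-Civita connection.

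\subsection{Spin $3/2$}

Let the Dirac matrices be hermitian for the Dirac form, with $\bar\epsilon\gamma(n)\epsilon>0$ for future-directed timelike $n$ and $\epsilon\ne0$. On vector-spinors with the form $\bar\psi_\mu\psi'^\mu$, the massive Rarita--Schwinger operator is
\begin{equation}
(P\psi)^\mu=\ii\gamma^{\mu\nu\rho}\Dc_\nu\psi_\rho,\qquad \Dc_\mu=\nabla_\mu+\tfrac{\ii m}{2}\gamma_\mu ,
\end{equation}
where $\gamma^{\mu\nu\rho}$ is the antisymmetrised product. It obeys the standard identities (see~\cite{DeserWaldron})
\begin{equation}\label{eq:RSid}
(P\Dc\epsilon)^\mu=\ii\beta^\mu\epsilon,\qquad \Dc_\mu(P\psi)^\mu=\ii\beta^\mu\psi_\mu,\qquad
\beta^\mu=\tfrac12(\Tc^{\mu\nu}+3m^2g^{\mu\nu})\gamma_\nu .
\end{equation}
Under the dominant energy condition, $\bar\epsilon\beta(n)\epsilon\ge\frac32m^2\bar\epsilon\gamma(n)\epsilon$ for future-directed timelike $n$.

\begin{prop}
The Rarita--Schwinger theory of mass $m>0$ is consistent on every spacetime obeying the dominant energy condition.
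\end{prop}

\begin{proof}
We first construct Green operators on any globally hyperbolic such spacetime. Let $(J\psi)^\mu=\psi^\mu-\frac12\gamma^\mu\gamma^\nu\psi_\nu$, so that $J^2=1$. Clifford algebra gives $JP\chi=P'\chi-\ii\nabla(\gamma^\mu\chi_\mu)$, where $P'$ has principal part $\ii\gamma^\nu\nabla_\nu$. Consider the system
\begin{equation}
P'\chi+\ii J\beta\epsilon=Jf,\qquad \ii\beta^\mu(\chi_\mu+\Dc_\mu\epsilon)=\Dc_\mu f^\mu .
\end{equation}
Its principal part is block diagonal. After multiplication by $-\ii\gamma(n)$, for a timelike field $n$, its symbol is hermitian for a positive fibre metric and is positive on future-directed timelike covectors. Such symmetric hyperbolic systems have advanced and retarded solutions with causal support~\cite[Sec.~5]{Baer}.

For either solution, put $\psi=\chi+\Dc\epsilon$ and $\varphi=\gamma^\mu\chi_\mu$. Then $P\psi=f-\ii J\nabla\varphi$, and~\eqref{eq:RSid} gives $\Dc_\mu(J\nabla\varphi)^\mu=0$. This equation has principal part $\frac12\Box$, so the support of $\varphi$ forces $\varphi=0$. Hence $P\psi=f$.

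For positivity we adapt Witten's argument~\cite{Witten}, which was applied to linearised supergravity in~\cite{HS}. On a spacelike Cauchy surface $\Sigma$ with future unit normal $n$, define $\omega(\psi',\psi)=-\int_\Sigma n_\nu\bar\psi'_\mu\gamma^{\mu\nu\rho}\psi_\rho$. For $\psi=Ef$, Green's formula gives
\begin{equation}
\ii(f,Ef)=\omega(\psi,\psi)=\|\psi\|^2-\|\gamma^i\psi_i\|^2 .
\end{equation}
Here the norms are the positive $L^2(\Sigma)$ norms, and only tangential components occur. For compactly supported $\epsilon$ and any $\psi$, Stokes' theorem gives $\omega(\Dc\epsilon,\psi)=\ii\int_\Sigma\bar\epsilon\,n_\mu(P\psi)^\mu$. Put $\Dc_\Sigma=\gamma^i\Dc_i$. For a solution $\psi$, it follows from~\eqref{eq:RSid} that
\begin{equation}\label{eq:witten}
\omega(\psi,\psi)=\|\psi-\Dc\epsilon\|^2+\int_\Sigma\bar\epsilon\beta(n)\epsilon-\|\gamma^i\psi_i-\Dc_\Sigma\epsilon\|^2 .
\end{equation}

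Take normal coordinates $(t,\vec y)$ at a given point. Cut off $g-\eta$ to obtain a metric that equals $g$ within coordinate distance $r$ and equals $\eta$ beyond $2r$. Its curvature is bounded uniformly as $r\to0$. Let $\Sigma=\{t=0\}\cong\RR^3$. For small $r$, and for either sign of $m$,
\begin{equation}\label{eq:coerc}
\int_{|\vec y|>r}|\Dc\epsilon|^2+\int_\Sigma\bar\epsilon\beta(n)\epsilon\ge\tfrac12m^2\|\epsilon\|^2 .
\end{equation}
To see this, note that the energy condition handles $|\vec y|\le r$. For $|\vec y|\ge2r$ the integrand is at least $\frac12|\partial\epsilon|^2+\frac34m^2|\epsilon|^2$. In between it is at least $\frac13|\partial\epsilon|^2-C|\epsilon|^2$, with $C$ independent of $r$. The negative term is absorbed using Hardy's inequality
\begin{equation}
\int_{|\vec y|>r}|\partial\epsilon|^2\ge\frac14\int_{|\vec y|>r}\frac{|\epsilon|^2}{|\vec y|^2}.
\end{equation}

The formal adjoint of $\Dc_\Sigma$ is the same operator with $m$ replaced by $-m$. By~\eqref{eq:witten} with $\psi=0$ and~\eqref{eq:coerc}, it is bounded below on test spinors. Elliptic regularity and cutoffs at infinity show that it has no $L^2$ kernel. So $\Dc_\Sigma$ has dense range on test spinors.

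Now let $f$ be supported in the Cauchy development of $\Sigma\cap\{|\vec y|<r/2\}$. Then $\psi|_\Sigma$ is supported in that ball. The first two terms on the right of~\eqref{eq:witten} have a nonnegative sum by~\eqref{eq:coerc}, and the third can be made arbitrarily small. Thus $\ii(f,Ef)\ge0$.
\end{proof}

This example gives an independent check of Theorem~\ref{thm:rigid}(b). The matrix $\beta(k)$ is singular when $k^2+2\Tc(k,k)/(3m^2)=0$, to first order in $\Tc$. This is the dispersion relation given by $\Rs=1/(3m^2)$.

\subsection{Spin $2$}

It is convenient to obtain the Fierz--Pauli operator by Kaluza--Klein reduction. Add a coordinate $w$, use the metric $\tilde g=g-\dd w^2$, and consider tensors proportional to $e^{\ii mw}$. On symmetric tensors use the fibre form $\bar h^{ab}h_{ab}-\frac12|\tr h|^2$, which has signature $(10,5)$. On covectors use $\bar\xi^a\xi_a$. Put $(\Gc\xi)_{ab}=\sqrt2\,\nabla_{(a}\xi_{b)}$.

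Let $L$ and $L'$ be the Lichnerowicz wave operators on symmetric tensors and on covectors. They reduce to normally hyperbolic operators in four dimensions. If $g$ is Ricci-flat, the linearised Einstein operator is $\tilde P=L+\Gc\Gc^\dagger$, and
\begin{equation}
L\Gc=\Gc L',\qquad \Gc^\dagger\Gc=-L',\qquad \tilde P\Gc=0 .
\end{equation}
Let $\jmath$ be the inclusion of the tensors with $h_{wa}=0$. The Fierz--Pauli operator is $P=\jmath^\dagger\tilde P\jmath$, and we use the same expression on general backgrounds.

\begin{prop}
On every globally hyperbolic Ricci-flat spacetime, the Fierz--Pauli operator of mass $m>0$ has Green operators and a Hadamard state.
\end{prop}

\begin{proof}
Since $m\ne0$, the equation $(\Gc\xi)_{wa}=h_{wa}$ is solved by a differential operator $\xi=\varsigma h$:
\begin{equation}
\xi_w=\frac{h_{ww}}{\sqrt2\,\ii m},\qquad \xi_\mu=\frac{\sqrt2\,h_{w\mu}-\nabla_\mu\xi_w}{\ii m}.
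\end{equation}
It satisfies $\varsigma\Gc=1$ and $\varsigma L=L'\varsigma$. Define $\pi$ by $\jmath\pi=1-\Gc\varsigma$. Then $\pi\jmath=1$ and $\pi\Gc=0$. It follows that $\Gc^\dagger E_L^\pm\pi^\dagger=0$, and hence $P\pi E_L^\pm\pi^\dagger=\jmath^\dagger\pi^\dagger=1$. So $E^\pm=\pi E_L^\pm\pi^\dagger$ are Green operators.

Let $\omega$ be the conserved charge of $L$, normalised by $\omega(E_Lf,h)=\ii(f,h)$ for solutions $h$. Put $h_f=\jmath Ef=E_L\jmath\pi\pi^\dagger f$. The identities above give
\begin{equation}
Lh_f=0,\qquad \Gc^\dagger h_f=0,\qquad \ii(f',Ef)=\omega(h_{f'},h_f).
\end{equation}
Moreover, $\omega(\Gc\xi,h)=0$ for spatially compact solutions of $L'\xi=0$ and $Lh=0$ with $\Gc^\dagger h=0$. This includes $h=\Gc\xi'$ with $L'\xi'=0$.

Fix a spacelike Cauchy surface $\Sigma$ with future unit normal $n$. Write $\equiv$ for equality modulo smooth kernels acting on Cauchy data. We use the standard frequency splitting; see~\cite{GerardBook} and, for tensors, \cite{GMW}. Its construction is symbolic, so it applies on any $\Sigma$ with properly supported operators. It provides first order pseudodifferential operators $B_\pm$, with scalar principal symbols $\pm|\vec k|$, such that a solution has only future-directed (respectively, past-directed) singularities exactly when $\ii\nabla_nh-B_\pm h$ is smooth on $\Sigma$. Each solution is the sum of two such solutions. Their values $a_\pm$ on $\Sigma$ depend pseudodifferentially on the Cauchy data, and
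\begin{equation}
\omega(h,h)\equiv\omega_+(a_+,a_+)-\omega_-(a_-,a_-),\qquad \omega_\pm(a,a)=\pm(a,(B_\pm+B_\pm^\dagger)a)_\Sigma .
\end{equation}
The same splitting applies to $L'$. Since $\Gc$ preserves the sign of the frequency, it induces first order operators $\Gc_\pm$ on $\Sigma$. Their principal symbols are those of $\Gc$ at null covectors, and are injective. We have
\begin{equation}\label{eq:iso}
\omega_\pm(\Gc_\pm\,\cdot\,,\Gc_\pm\,\cdot\,)\equiv0,\qquad \omega_\pm(\Gc_\pm\,\cdot\,,a_\pm)\equiv0\quad\text{when }\Gc^\dagger h=0 .
\end{equation}

Fix one sign and drop it from the notation for $a$. Split the tensor bundle into positive and negative subbundles, of ranks $10$ and $5$. The principal symbol of $\omega_\pm$ is $2|\vec k|$ times the fibre form. The usual construction of a square root therefore gives an elliptic operator $(R,R')$, with components in the two subbundles, such that $\omega_\pm(a,a)\equiv\|Ra\|^2-\|R'a\|^2$.

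Put $X=R\Gc_\pm$ and $Y=R'\Gc_\pm$. By~\eqref{eq:iso}, $X^*X\equiv Y^*Y$. Thus the symbol of $Y$ is injective. It maps between bundles of rank $5$, so $Y$ is elliptic. Using a parametrix, set $S=XY^{-1}$. Then~\eqref{eq:iso} gives $S^*S\equiv1$, and $R'a\equiv S^*Ra$ when $\Gc^\dagger h=0$. For such $h$,
\begin{equation}
\omega_\pm(a,a)\equiv\|(1-SS^*)Ra\|^2=:\mu^\pm(h,h)\ge0 .
\end{equation}

On these solutions we therefore have $\omega=\mu^+-\mu^-+\vartheta$, where $\vartheta$ is a hermitian form on Cauchy data with smooth kernel. By the domination lemma of~\cite{FewsterStrohmaier}, there is a form $\vartheta'\ge0$ with smooth kernel such that $\vartheta+\vartheta'\ge0$. Define
\begin{equation}
\Lambda^+(f',f)=(\mu^++\vartheta+\vartheta')(h_{f'},h_f),\qquad \Lambda^-(f',f)=(\mu^-+\vartheta')(h_{f'},h_f).
\end{equation}
These forms are positive, annihilate the range of $P$, and have difference $\ii(f',Ef)$. Up to smooth kernels, $\Lambda^\pm$ depends only on $a_\pm$. So $\Lambda^+$ is singular only at future-directed null covectors, and $\Lambda^-$ only at past-directed ones.
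\end{proof}

The use of a gauge complex on Cauchy data follows the approach to linearised gravity in~\cite{GMW,GerardLG}. This completes the proof of Theorem~\ref{thm:main}.

\section{Conclusion}\label{sec:conc}

We have determined the massive spins that Green-hyperbolic field theories can carry. They are exactly $s\le2$ on vacuum spacetimes, and exactly $s\le\frac32$ under the dominant energy condition. The obstruction is local and is present for arbitrarily weak curvature. It cannot be removed by auxiliary components, higher derivatives, curvature couplings or finitely many additional particles. Theorem~\ref{thm:rigid} also constrains the theories that do exist: through second order, a vacuum wave cannot distinguish any of their polarisations from a minimally coupled scalar field.

The results concern linear differential equations in four dimensions, with finitely many components and with the metric as the only background field. They do not apply to composite particles or to infinite towers, and they do not exclude effective theories used below a cutoff. Gauge theories have no Green operators and lie outside the definition. For the Rarita--Schwinger field we have proved positivity only locally, which is all that Theorem~\ref{thm:main} requires.

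Two questions remain open here. The first is the analogue of Theorem~\ref{thm:main} for a nonzero cosmological constant, where the particle content must be defined on de Sitter or anti-de Sitter spacetime. The second is the question raised in~\cite{FewsterPol} of a refined polarisation set that detects the physical degrees of freedom. The frame $W$ separates them on plane-fronted waves, and it would be useful to have a counterpart on a general background.

\end{document}
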